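\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{topsep=3pt,itemsep=1pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\BIG}{\mathrm{Big}}
\newcommand{\improve}{\mathsf{improve}}

\title{A Polynomial-Time 1.81-Approximation for\\ Makespan Minimization with Restricted Assignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study makespan minimization in the restricted assignment setting, where each job has one size and a set of machines that may process it. For every constant $\eps>0$ we give a deterministic polynomial-time algorithm with approximation ratio $\frac{5+\sqrt5}{4}+\eps\approx 1.809+\eps$. The best published ratios are $2$ in polynomial time, due to Lenstra, Shmoys and Tardos, and $11/6+\eps$ in quasi-polynomial time, due to Jansen and Rohwedder.

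Our algorithm rounds the configuration LP in two stages. The first stage makes all non-zero values of the fractional assignment at least a constant, while retaining the inequalities that a local search needs. The second stage is a recursive local search of logarithmic depth. It consults the fractional assignment to decide which moves to pursue and which jobs to keep off each machine, and this is what takes the ratio below $11/6$.
\end{abstract}

\section{Introduction}

Minimizing the makespan on unrelated machines, or $R||C_{\max}$, is one of the central problems of scheduling theory. Lenstra, Shmoys and Tardos \cite{LST90} gave a $2$-approximation by LP rounding and proved that a ratio below $3/2$ is NP-hard. Li \cite{Li21} showed that the ratio $2+\eps$ can be reached in nearly-linear time. The running time at ratio $2$ is thus essentially settled, and the main remaining question is the ratio itself.

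Most work on that question concerns the \emph{restricted assignment} setting. We are given a set $M$ of $m$ machines and a set $J$ of $n$ jobs. Job $j$ has a size $p_j>0$ and a set $\Gamma(j)\subseteq M$ of permitted machines. The goal is an assignment $\sigma\in M^J$ with $\sigma_j\in\Gamma(j)$ that minimizes $\max_i\sum_{j\in\sigma^{-1}(i)}p_j$. The $3/2$-hardness already holds here.

Svensson \cite{Sve12} proved that the configuration LP of this problem has integrality gap at most $33/17$. His local search is not known to run in polynomial time, so the result estimates the optimum without producing a schedule. Jansen and Rohwedder \cite{JR20} lowered the bound to $11/6$ and obtained an $(11/6+\eps)$-approximation in quasi-polynomial time. In polynomial time, the best published ratio for arbitrary sizes is still $2-1/m$ \cite{SV05}; see \cite{Xef26} for a recent account. Constants below $2$ are known in special cases, such as two job sizes \cite{CKL15,Ann19} and two permitted machines per job \cite{EKS14}.

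\subsection{Our Results}

We obtain, in polynomial time, a ratio below both $2$ and $11/6$.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a deterministic polynomial-time $\big(\frac{5+\sqrt5}{4}+\eps\big)$-approximation algorithm for makespan minimization with restricted assignment. In particular, there is a polynomial-time $1.81$-approximation.
\end{theorem}

The guarantee is relative to the configuration LP. Letting $\eps\to0$ gives the following.

\begin{coro}
The configuration LP for restricted assignment has integrality gap at most $\frac{5+\sqrt5}{4}$.
\end{coro}

The exponent of the running time is polynomial in $1/\eps$ and very large. We do not obtain anything close to the nearly-linear time of \cite{Li21}.

\subsection{Our Techniques}

Our starting point is the analysis of Jansen and Rohwedder \cite{JR20}, which refines that of Svensson \cite{Sve12}. Scale the optimum to $1$, allow load $1+h$, and give job $j$ the price $\min\{p_j,h\}$. To make room for a job, a machine bars some jobs from entering and tries to get rid of the barred jobs it holds. Its \emph{surplus} is, roughly, the price of those jobs minus the price that the LP can place there. While the total surplus is positive, the search can continue. A machine that cannot take a small job of size $p$ has surplus $2h-1-p$. A machine that evicts small jobs for a big one may have deficit $1-h$. Pairing the two, with $p=1/2$, gives $h=5/6$. We take the prices, the notion of a stuck job, the size thresholds for big jobs and this pairing from \cite{JR20}.

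\paragraph{Polynomial time.} We make progress in batches, in the spirit of the lazy local search of \cite{AKS17,Ann19} and its recursive form in \cite{BLM24}. For this, every step of the search must add a surplus bounded away from $0$. The obstacle, already pointed out in \cite{JR20}, is a long chain of big jobs of different sizes. A machine on such a chain has surplus proportional to an LP value, which may be tiny. We therefore first round the LP solution to multiples of a constant. Chakrabarty, Khanna and Li \cite{CKL15} coarsened the LP for two sizes, following Feige \cite{Fei08}, and from them we borrow the idea of letting small jobs follow the big ones. We must in addition keep the matching constraints of big jobs exact. We do so by cutting long alternating paths, and we pay for each cut by displacing more small jobs.

\paragraph{Going below $11/6$.} The pairing is tight for a machine that holds a job of size $1/2$ and immovable small jobs of volume $h-1/2$, while a job of size $1$ waits for it. Suppose the LP gives this machine a job of size $1$ with probability $a$, and two jobs of size $1/2$ otherwise. If $ah\le h-1/2$, the immovable jobs, which the LP must put elsewhere, pay for the waiting job, and we can ignore the move. Otherwise the deficit is only $(1-a)(1-h)\le\frac{1-h}{2h}$. This equals the surplus $2h-3/2$ of the partner when $h=\frac{1+\sqrt5}{4}$.

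The two ideas interfere. The second requires barring jobs of size about $1/2$ from machines whose surplus is smaller than the error made by the first. We charge this error to the barred jobs. A job that cannot afford the charge is not barred. Such a job either has many machines to go to, or has one \emph{home} machine that we prepare in advance to have a large surplus.

\subsection{Other Related Work}

The configuration LP was introduced for the related Santa Claus problem by Bansal and Sviridenko \cite{BS06}, who also used the forest structure of big items. Our rounding uses the argument of Beck and Fiala \cite{BF81} and proceeds one bit at a time as in \cite{LSV86}. Alternating paths were cut into short pieces for a similar purpose by Chekuri, Vondr\'ak and Zenklusen \cite{CVZ11}.

\medskip\noindent{\bf Organization.} Section~\ref{sec:prelim} fixes notation and proves a rounding lemma. Section~\ref{sec:sparse} constructs the sparse fractional assignment. Section~\ref{sec:search} gives the local search and proves Theorem~\ref{thm:main}.

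\section{Preliminaries}\label{sec:prelim}

We write $p(X)=\sum_{j\in X}p_j$, and likewise for other vectors, and $(a)_+=\max\{a,0\}$. Let $\eps\le10^{-4}$ be sufficiently small, with $1/\eps$ an integer. Let $h$ be the least multiple of $\eps$ that is at least $\frac{1+\sqrt5}4$. Then $h\le0.81$ and $4h^2-2h-1\ge0$. Define
\begin{gather*}
\theta=2h-1\approx0.618,\qquad \omega=3h-2\approx0.427,\qquad y=4h-3\approx0.236,\\
T=1+3\eps,\qquad U=1+h+30\eps,\qquad W=U-\eps .
\end{gather*}
Note that $2-2h<\omega$. We also use a sequence of ever smaller constants:
\[
\eta=\eps^3,\qquad \psi=\eta^4,\qquad \xi=\psi^2,\qquad 1/D,\qquad \beta=D^{-2},\qquad c=\beta/(2D^2),
\]
where $D$ is the least power of two that is at least $\xi^{-3}$.

\subsection{The Configuration LP}

By binary search and scaling, we may assume that the target makespan is $1$ and that all $p_j\le1$. The configuration LP asks for a distribution, for each machine $i$, over sets $C$ of jobs permitted on $i$ with $p(C)\le1$. The marginals $x^0_{ij}=\Pr[j\in C]$ must satisfy $\sum_ix^0_{ij}=1$. In polynomial time one can either prove infeasibility or find a solution with $p(C)\le1+\eps$ \cite{BS06}. We turn such a solution into a schedule of makespan at most $U$, which proves Theorem~\ref{thm:main} after rescaling $\eps$.

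Round every size above $\omega$ up to a multiple of $\eps$. Now $p(C)\le T$ for every configuration. A job is \emph{light} if $p_j\le\omega$, \emph{middle} if $\omega<p_j\le\theta$, and \emph{big} if $p_j>\theta$. Light and middle jobs are \emph{small}. A big job is \emph{huge} if $p_j\ge h$. Let $\BIG_{\le\tau}$ be the set of big jobs of size at most $\tau$. A configuration has at most two non-light jobs. Since $\theta+\omega>T$, a big job is the only non-light job of its configuration.

The \emph{price} of job $j$ is $z_j=\min\{p_j,h\}$. For a fractional assignment $x$, let $\ell_i(X)=\sum_{j\in X}z_jx_{ij}$ and $\ell_i=\ell_i(J)$. We write $\ell^0_i$ for the same quantities under $x^0$.

\subsection{A Rounding Lemma}

\begin{lemma}[after \cite{BF81}]\label{lem:choice}
Suppose we are given several finite sets of vectors of $\ell_1$-norm at most $\Delta$, and a distribution on each set. In polynomial time we can choose one vector from each set so that, in every coordinate, the sum of the chosen vectors is within $2\Delta$ of the sum of the expectations.
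\end{lemma}
\begin{proof}
Treat the probabilities as variables, and let $F$ be the set of vectors whose variable is fractional. Call a coordinate $a$ heavy if $\sum_{v\in F}|v_a|>2\Delta$. Fewer than $|F|/2$ coordinates are heavy, and at most $|F|/2$ sets meet $F$. So we can change the fractional variables, preserving all heavy coordinates and the total of each set, until one more variable is integral. We repeat this. Once a coordinate is not heavy, it changes by at most $2\Delta$.
\end{proof}

\section{A Sparse Fractional Assignment}\label{sec:sparse}

We construct a modified instance, in which machine $i$ has a capacity $U_i$, together with a fractional assignment $x$. There are three kinds of machines.
\begin{itemize}
\item A \emph{normal} machine has $U_i=U$. We set $W_i=W$.
\item A \emph{seat} has $U_i=1$ and permits only huge jobs. We set $W_i=1$.
\item A \emph{stub} has $U_i=U-1$ and permits only small jobs.
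\end{itemize}
In the new instance, $\Gamma(j)=\{i:x_{ij}>0\}$ and $N(i)=\{j:x_{ij}>0\}$. Some middle jobs are declared \emph{tethered}, and each of them has a normal machine as its \emph{home}. For a small job $j$ define the allowance
\[
\phi_{ij}=\begin{cases}0&\text{if $j$ is light, or is tethered with home $i$,}\\ 6\eta&\text{if $j$ is tethered with another home,}\\ \psi/\eps&\text{otherwise.}\end{cases}
\]
For a set $S\subseteq N(i)$ of small jobs and a number $t$, let
\[
D_i(S)=\sum_{j\in S}p_j(1-x_{ij}-\phi_{ij})_+,\qquad R_i(t)=\{k\in N(i)\text{ big}:p_k+t>W_i\}.
\]
Thus $D_i(S)$ is about the volume of $S$ that $x$ puts on other machines, and $R_i(t)$ contains the big jobs that are refused next to a load of $t$.

\begin{definition}
Let $i$ be normal and let $S_0\subseteq N(i)$ be a set of light jobs with $s=p(S_0)<2-2h$. The pair $(S_0,\lambda)$ is \emph{admissible} if $\lambda\ge W-1-s$, and either $\lambda\ge T/2$ or $\ell_i(R_i(s+T/2))>D_i(S_0)$. We denote by $\Lambda_i(\lambda)$ the set of middle jobs in $N(i)$ of size more than $\lambda$, excluding those tethered to other machines.
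\end{definition}

\begin{theorem}\label{thm:sparse}
In polynomial time we can construct such an instance, $x$, and the tethered jobs, so that any assignment respecting the capacities yields a schedule of makespan at most $U$ for the original instance, and the following hold. In (P3) and (P4), $i$ is normal, $S\subseteq N(i)$ is any set of small jobs with $p(S)\le2$, and $\tau$ is a multiple of $\eps$.
\begin{enumerate}[label=(P\arabic*)]
\item $\sum_ix_{ij}=1$ for all $j$, and all non-zero $x_{ij}$ are at least $\beta$. Every machine has $\ell_i\le1+4\eps$ and $\ell_i(\BIG_{\le1})\le h-c$. A stub has $\ell_i\le1+4\eps-h$.
\item If $j$ is tethered with home $i$, then $x_{ij}\ge1-5\eta$. Moreover $\ell_i(\{j':p_{j'}>y\})\le p(F_i)+\theta+\eps$, where $F_i$ is a set of small jobs of size more than $y$ whose only permitted machine is $i$.
\item $\ell_i(R_i(p(S)))\le D_i(S)$. If $\theta<\tau<h$ and $R_i(\tau+p(S))\ne\emptyset$, then
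\[\ell_i\big(R_i(\tau+p(S))\cup\BIG_{\le\tau}\big)\le\tau-c+D_i(S).\]
\item If $(S_0,\lambda)$ is admissible and $S\supseteq S_0$, then
\begin{align*}
\ell_i\big(\Lambda_i(\lambda)\cup R_i(\tau+p(S))\big)&\le\theta+\eps+D_i(S)&&\text{for }\tau\le\theta,\tag{a}\\
\ell_i\big(\Lambda_i(\lambda)\cup R_i(\tau+p(S))\cup\BIG_{\le\tau}\big)&\le\min\{\tau,h\}+\psi/10+D_i(S)&&\text{for }\tau>\theta.\tag{b}
\end{align*}
\end{enumerate}
\end{theorem}

Sections~\ref{sec:big} to~\ref{sec:seats} describe the construction, and Section~\ref{sec:verify} verifies the properties.

\subsection{Rounding the Big Jobs}\label{sec:big}

The \emph{class} of a big job is its size. The class of a configuration is that of its big job, or $0$ if it has none. Let $x^0_{iq}$ be the probability of class $q$ on machine $i$. Let $q_i$ be the largest $q\ge0$ such that the classes $\ge q$ have total probability more than $1/4$. Machine $i$ is \emph{flat} if $q_i\ge h$. On a machine that is not flat, the classes above $q_i$ are \emph{high}; they have total probability at most $1/4$. A flat machine has no high classes.

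A small job $j$ is \emph{primary} on $i$ if $x^0_{ij}>1/2$. For a small job $j$ and a class $q$ of positive probability on $i$, let $a_{ijq}=\Pr[j\notin C\mid C\text{ has class }q]$.

We divide the jobs into at most $1/\eps$ \emph{types}: one for each size above $\omega$, one for sizes in $(y,\omega]$, and one for sizes up to $y$. For a high class $q$ of $i$, define a vector $v_{iq}$ indexed by machine--type pairs. Its entry for a machine $i'\ne i$ and a type $t$ is
\[
\sum_{j\text{ of type $t$, primary on }i,\ x^0_{ij}<1}p_j\,a_{ijq}\,\frac{x^0_{i'j}}{1-x^0_{ij}},
\]
and its entries for $i$ are $0$. It records where the primary jobs displaced by class $q$ go, and $\|v_{iq}\|_1\le3$. For a vector $d$, let $V(d)=\sum d_{iq}v_{iq}$, summed over all high classes. Since $\sum_qx^0_{iq}a_{ijq}\le1-x^0_{ij}$, all entries of $V(x^0)$ are at most $T$.

Each pair of a big job $k$ and a machine $i$ with $x^0_{ik}>0$ is an \emph{ordinary} edge of value $x^0_{ik}$. If the class of $k$ is high on $i$, we add a parallel \emph{extra} edge of value $0$. Let $n_{iq}$ and $w_{iq}$ be the total values of the ordinary and the extra edges of class $q$ at $i$, and let $d_{iq}=n_{iq}+w_{iq}/\eps$. Extra edges will not count against the limit of one big job per machine. In return they displace $1/\eps$ times as much.

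\begin{lemma}\label{lem:big}
In polynomial time we can make all edge values multiples of $1/D$, so that each big job has total value $1$ and
\[
\sum_qn_{iq}\le1,\qquad|n_{iq}-x^0_{iq}|+w_{iq}=O(1/D),\qquad V(d)\le V(x^0)+O\big(1/(\eps\sqrt D)\big)\text{ entrywise},
\]
for all machines $i$ and classes $q>0$.
\end{lemma}
\begin{proof}
By the integrality of bipartite flows, we can first round every value to an adjacent multiple of $u$, where $1/u$ is the least power of two that is at least $nmD$. This keeps the job totals and the bounds $\sum_qn_{iq}\le1$, and changes all the other quantities by $O(1/D)$. We now show how to pass from multiples of $u$ to multiples of $2u$, and repeat until $u=1/D$.

Call an edge odd if its value is an odd multiple of $u$. Each job has an even number of odd edges, and we pair them up. At each machine, we first pair up odd edges of the same class and the same kind (ordinary or extra). At most one edge of each class and kind is left over; we \emph{mark} it if its class is high. We then pair up the leftover ordinary edges, leaving at most one. The pairs link the odd edges into paths and even cycles. If we add $+u$ and $-u$ alternately along each of them, all values become even and the job totals are preserved. The ordinary total of a machine changes only if it is odd, so it stays at most $1$. Only marked edges affect $V(d)$.

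A path or cycle may contain many marked edges, so we cut it first. A pair at a machine is \emph{cuttable} if it contains a marked edge; fix one such edge $e$ in it. To cut the pair, we remove the link between its two edges, so that they may get unrelated signs. If $e$ then gets the sign $+$, we subtract $u$ from $e$ and add $2u$ to its extra copy instead. This has the same effect on parities and job totals, and the ordinary total of the pair cannot increase. Compared with adding $u$ to $e$, it raises $V(d)$ by at most $(2u/\eps)v_e$, where $v_e$ is the vector $v_{iq}$ of the machine and class of $e$.

Let $K=\lceil u^{-1/2}\rceil$. Along each path and cycle, group the cuttable pairs into blocks of $K$ consecutive ones, with fewer than $K$ left over. We cut one pair per block, chosen by Lemma~\ref{lem:choice} with the vectors $(2u/\eps)v_e$ and uniform distributions. Distinct marked ordinary edges belong to distinct $(i,q)$, each with $d_{iq}\ge u$. So the cuts cost at most $\frac2{\eps K}V(d)+O(u/\eps)$.

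Each resulting piece has $O(K)$ marked edges and two opposite alternating signings. A signing changes $V(d)$ by a vector of norm $O(Ku/\eps)$. We choose the signings by Lemma~\ref{lem:choice}, again with uniform distributions. As long as $V(d)\le2$, the whole step raises each entry by $O(\sqrt u/\eps)$. It changes each $n_{iq}$ and $w_{iq}$ by $O(u)$. Summing the geometric series proves the lemma, and also shows that $V(d)\le2$ throughout.
\end{proof}

From now on $x_{ik}$, for a big job $k$, is the sum of the values of the ordinary and the extra edge.

\subsection{Adjusting the Small Jobs}

\paragraph{Following the big jobs.} Let $j$ be primary on $i$, with $x^0_{ij}<1$. We change its total mass outside $i$ to
\[
1-x^0_{ij}+\sum_{q\text{ high}}(d_{iq}-x^0_{iq})a_{ijq},
\]
distributed in the same proportions as before, and keep the rest on $i$. Other small jobs are unchanged. Call the result $x'$. Each value changes by $O(1/(\eps^2D))$. The volumes that machines receive from jobs primary elsewhere change by $V(d)-V(x^0)$. For every $j$ primary on $i$,
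\begin{equation}\label{eq:follow}
1-x'_{ij}\ge\sum_{q\text{ high}}d_{iq}a_{ijq}.
\end{equation}

\paragraph{Homes.} A small job $j$ is a \emph{resident} of $i$ if $x^0_{ij}\ge1-\eta$. Machine $i$ is a \emph{home} if its residents include a middle job and have total size more than $h+\eps$. On a machine with a middle resident, a big job appears with probability at most $\eta$, and so $q_i=0$.

For a home $i$, let $G_i$ be the set of its residents of size more than $y$. We call these jobs \emph{special}. Let $\Delta_i=\sum_{j\in G_i}p_j(1-x'_{ij})\le1.01\eta$. We choose one job $j^*\in G_i$ to be \emph{movable}, and scale its mass outside $i$ so that it totals $\Delta_i/p_{j^*}\le4.5\eta$. The other jobs of $G_i$ form the set $F_i$ and are assigned entirely to $i$. If each $j$ were chosen with probability $p_j(1-x'_{ij})/\Delta_i$, all values would be preserved in expectation. (If $\Delta_i=0$, the choice is arbitrary.) By Lemma~\ref{lem:choice} we can make the choices so that the volume of each type on each machine changes by $O(\eta)$. If $j^*$ is a middle job, it is tethered with home $i$.

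\paragraph{Making the values discrete.} For each small job, lay its values out consecutively on $[0,1]$, with the home first if the job is special. Cut $[0,1]$ into pieces of length $\beta$. Each piece defines a distribution over machines. We assign each piece entirely to one of these machines by Lemma~\ref{lem:choice}. The coordinates are the volumes per machine and type, with special jobs counted separately. Each such volume changes by at most $2\beta$, and each value increases by at most $2\beta$. This defines $x$ on small jobs.

\subsection{Machines Reserved for Huge Jobs}\label{sec:seats}

Consider a machine on which huge jobs now have total value exactly $1$. It is flat, so it has no extra edges and no other big jobs. We split it into a seat, which takes its huge jobs, and a stub, which takes its small jobs. The two capacities add up to $U$. All other machines are normal. It remains to create slack on the seats.

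By shifting values around cycles, we make the graph between seats and huge jobs a forest, with all values still multiples of $1/D$. Call a huge job \emph{terminal} if it is adjacent to a normal machine. We apply two reductions as long as possible.
\begin{itemize}
\item If a seat has one neighbour, we assign that job to it for good and delete both.
\item If a seat has two neighbours and neither is terminal, we delete the seat and merge the two jobs into one job of size $1$, which inherits their other edges. These have total value $1$. When the merged job is placed, one of the two original jobs goes to that seat and the other to the deleted seat.
\end{itemize}
Now every leaf of the forest is a terminal job, and every seat has a terminal neighbour or degree at least $3$.

Root each tree and order the children of every vertex. For each seat we pick a path to a terminal job. If the seat has a terminal neighbour, the path is that edge. Otherwise it goes to the second child and then follows first children down to a leaf. Paths of the second kind are edge-disjoint, so every edge lies on at most two paths. Extend each path by an edge from its terminal job to a normal machine. Along each path, starting at the seat, we alternately subtract and add $2c$.

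The job totals are unchanged, and each seat now has total value $1-2c$. A terminal job ends at most $2D$ paths, and a normal machine has at most $2D$ big neighbours. So the total value of big jobs on a normal machine grows by at most $8D^2c=4\beta$. This completes the construction.

\subsection{Proof of Theorem~\ref{thm:sparse}}\label{sec:verify}

Fix a machine $i$, and let $C$ be its random configuration in the original LP solution. For a union $X$ of types, the construction gives
\begin{equation}\label{eq:types}
\ell_i(X\setminus\{\text{special jobs}\})\le\ell^0_i(X)+\xi,\qquad \ell_i(X)\le\ell^0_i(X)+\eps/10 .
\end{equation}
For a small job, $x_{ij}\le x^0_{ij}+\xi$ if $j$ is not special, and $x_{ij}\le x^0_{ij}+6\eta$ otherwise. So, for $p(S)\le2$,
\begin{equation}\label{eq:disp}
D_i(S)\ge\E[p(S\setminus C)]-\begin{cases}2\xi&\text{if all jobs of $S$ are light and not special,}\\24\eta&\text{always.}\end{cases}
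\end{equation}

\paragraph{Property (P1).} The bound on $\ell_i$ follows from \eqref{eq:types}. For a stub we apply it before the split and subtract $h$. Now consider the price of big jobs. On a machine that is not flat it was at most $h-3\eps/4$, and it grew by at most $\xi$. On a flat normal machine, after Lemma~\ref{lem:big}, big jobs have total value at most $1$ and huge jobs at most $1-1/D$. So the final price is at most $h-\eps/D+4\beta$. On a seat it is $h(1-2c)$. All three bounds are at most $h-c$.

\paragraph{Property (P2).} The bound on $x_{ij}$ holds by construction. A configuration of the home $i$ that contains a non-resident job of size more than $y$ misses residents of total size at least $y+h-T\ge0.04$. The expected missing size is at most $1.1\eta$, so this has probability at most $30\eta$. Hence $\ell^0_i(\{j':p_{j'}>y\})\le p(G_i)+31\eta$. Now use \eqref{eq:types} and $p(G_i)\le p(F_i)+\theta$.

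\paragraph{Property (P3).} We treat the first inequality as the case $\tau=0$ of the second. It is trivial if $R_i(p(S))$ is empty, so assume $R_i(\tau+p(S))\ne\emptyset$. Call a class $q>0$ \emph{refused} if $q+\tau+p(S)>W$. Let $X$ consist of the big jobs whose class is refused or at most $\tau$. We must show that $\ell_i(X)-\tau-D_i(S)\le-c$.

If $C$ has a refused class $q$, then
\begin{equation}\label{eq:refused}
p(S\setminus C)\ge p(S)-(T-q)>h-\tau+26\eps .
\end{equation}
Hence $e(C):=z(C\cap X)-\tau-p(S\setminus C)$ is at most $-\eps$ for such $C$, and at most $0$ for all $C$. In the following four cases $\E[e(C)]\le-\eps/4$, and we are done by \eqref{eq:types} and \eqref{eq:disp}.
\begin{enumerate}
\item \emph{Machine $i$ is flat.} Let $C$ contain a huge job that is not refused. If $\tau>0$, then $e(C)\le-\tau$. If $\tau=0$, then $p(S)>h$ and $e(C)\le-(2h-T)$. So $e(C)\le-\eps$ whenever $C$ contains a huge job.
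\item \emph{Class $q_i$ is refused.} Then the refused classes have probability more than $1/4$.
\item \emph{$\tau>q_i$.} Then $e(C)\le-\eps$ for all classes up to $q_i$, which have probability at least $3/4$.
\item \emph{$\tau=0$, and $i$ is a home whose movable job is not in $S$.} With probability at least $1-\eta$ the movable job is in $C$, and then $p(S\setminus C)\ge h-(T-y)\ge0.04$. A big job appears with probability at most $\eta$.
\end{enumerate}
In the remaining case, $\tau\le q_i$ and all refused classes are high. Let $r$ be the sum of $d_{iq}$ over the refused classes, so that $1/D\le r\le1/4+\xi$. Let $r_j=\sum_{q\text{ refused}}d_{iq}a_{ijq}\le r$.

Suppose first that $r<\eta^2$, that $i$ is not a home, and that $i$ has a middle resident. Then $\tau=q_i=0$ and $p(S)>h+29\eps$. So $S$ contains non-residents of total size at least $28\eps$, each with $1-x_{ij}-\phi_{ij}\ge\eta/2$. Thus $D_i(S)\ge14\eps\eta$, whereas $\ell_i(X)\le\eta^2+4\beta$, and we are done.

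Otherwise we claim that
\begin{equation}\label{eq:exact}
D_i(S)\ge\sum_{j\in S}p_jr_j-\eps r/2 .
\end{equation}
A job that is not primary on $i$ has $1-x_{ij}-\phi_{ij}\ge1/2-12\eta\ge r_j$. A primary job has $1-x'_{ij}\ge r_j$ by \eqref{eq:follow}. If $i$ is a home, its movable job lies in $S$, has allowance $0$, and takes over the whole displaced volume $\Delta_i$ of $G_i$. Making the values discrete costs at most $4\beta$. It remains to account for the allowance $\psi/\eps$ of primary middle jobs that are not special. If $r\ge\eta^2$, this costs at most $2\psi/\eps\le\eps r/4$. If $r<\eta^2$, these jobs are not residents, so $1-x_{ij}-\phi_{ij}\ge\eta/2\ge r_j$ and it costs nothing. This proves \eqref{eq:exact}.

By \eqref{eq:refused}, $\sum_{j\in S}p_jr_j\ge(h-\tau+26\eps)r$. Using $\sum_qn_{iq}\le1$, we get
\begin{align*}
\ell_i(X)-\tau-D_i(S)&\le\sum_{q\text{ refused}}\big((h-\tau)n_{iq}+hw_{iq}\big)+4\beta-(h-\tau+26\eps)r+\eps r/2\\
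&\le(h-\tau+\eps)r+4\beta-(h-\tau+25\eps)r\le-c .
\end{align*}

\paragraph{Property (P4).} Let $\nu=\theta$ in (a), and $\nu=\min\{\tau,h\}\ge\theta+\eps$ in (b). Let $X$ be the union of the types that meet the set on the left-hand side. Let $s=p(S_0)$, and let $H$ be the set of big jobs $k$ with $p_k+s+T/2>W$. Put $y'=y$ if $\lambda<T/2$, and $y'=0$ otherwise. Define
\[
f(C)=z(C\cap X)-p(S\setminus C),\qquad f_0(C)=z(C\cap H)-p(S_0\setminus C),\qquad Y(C)=f(C)+y'f_0(C)-\nu .
\]
We bound $Y(C)$ in three cases.
\begin{enumerate}
\item \emph{$C$ contains two middle jobs of $X$.} Then $\lambda<T/2$, so $y'=y$ and $s>W-1-T/2\ge h-\frac12+27\eps$. We have $f(C)\le T-s$ and $f_0(C)\le T-2\lambda-s\le-(\theta-s)$. Therefore
\[
Y(C)\le T-\theta-y\theta-(1-y)s\le-(4h^2-2h-1)+3\eps-27(1-y)\eps\le-\eps .
\]
\item \emph{$y'=y$ and $C$ contains a job $k\in H$.} Both $f(C)$ and $f_0(C)$ are at most $h+T-p_k-s\le\frac12-24\eps$. Since $(1+y)/2=\theta$, we get $Y(C)\le-\eps$.
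\item \emph{Otherwise} $y'f_0(C)\le0$. If $C$ has no big job, then $f(C)\le\theta$. If $\tau<h$ and the big job $k$ of $C$ has $p_k+\tau+p(S)>W$, then $f(C)\le\tau-26\eps$ as in \eqref{eq:refused}. For any other big job, $f(C)\le\nu-p(S\setminus C)$.
\end{enumerate}
Thus $Y(C)\le0$ always. In (b), moreover, $Y(C)\le-\eps$ if $C$ has no big job, and $Y(C)\le-\min\{\eps,p(S\setminus C)\}$ otherwise.

Admissibility gives $y'(\ell_i(H)-D_i(S_0))\ge0$. Add this quantity to the left-hand side, and apply \eqref{eq:types} and \eqref{eq:disp}. We find that the left-hand side is at most $\nu+D_i(S)+\E[Y(C)]+\eps/5$. This proves (a).

For (b), suppose that $i$ is a home, or that $S$ contains a middle job or a special job. In the first case $C$ has no big job with probability at least $1-\eta$. A middle job is missing from every configuration with a big job. A special job of another home is missing with probability at least $1-\eta$. In each case $\E[Y(C)]\le-\eps/2$, and (b) follows. Otherwise no special job and no allowance is involved. Then the error $\eps/5$ improves to $7\xi\le\psi/10$, and (b) follows again. \qed

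\section{Recursive Local Search}\label{sec:search}

We work in the instance of Theorem~\ref{thm:sparse} and maintain a partial assignment $\sigma$ that respects the capacities. A job \emph{fits} on a machine if it can be added without exceeding the capacity.

A fractional assignment can be rounded in polynomial time, within its support, so that each load grows by at most the largest job size \cite{LST90}. Applied to the small jobs, this gives loads at most $\ell_i+\theta\le U_i$. We start from this assignment and insert the big jobs one at a time.

A job may \emph{move} to any other machine of $\Gamma(j)$, with one exception: every move of a tethered job must start or end at its home. The reverse of a move is again a move.

\subsection{Barriers and Their Score}

A \emph{barrier} on machine $i$ is a set $B_i\subseteq N(i)$ of \emph{barred} jobs. Given barriers on all machines, we use the following terms.
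\begin{itemize}
\item A move is \emph{legal} if the job fits on its destination and is not barred there.
\item A job is \emph{active} if it is barred on its current machine. We write $A_i=B_i\cap\sigma^{-1}(i)$. The big job being inserted is also active until it is placed.
\item A small job that is not active is \emph{stuck} if it is barred on every machine to which it may move. We write $S_i$ for the set of stuck jobs on $i$.
\end{itemize}
Legal moves never make a job active, and never move a stuck job.

\begin{definition}\label{def:system}
In a \emph{barrier system} $\calB$, every barrier has one of five forms, each with a \emph{credit}.
\begin{enumerate}
\item \emph{Empty:} $B_i=\emptyset$. The credit is $0$.
\item \emph{Lock:} $B_i=N(i)$. The credit is $z(\sigma^{-1}(i))-\ell_i-\eps$.
\item \emph{Threshold:} $B_i=(\BIG_{\le\tau}\cap N(i))\cup B'$. Here $B'$ is empty, or $B'\subseteq\Lambda_i(\lambda)$ for an admissible $(S_0,\lambda)$ with $S_0\subseteq S_i$. All jobs of $A_i$ are big, one of them has size $\tau$, and $R_i(p(A_i)+p(S_i))\ne\emptyset$. The credit is $c$.
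\item \emph{Middle:} $B_i\subseteq\Lambda_i(\lambda)$ for an admissible $(S_0,\lambda)$ with $S_0\subseteq S_i$, and one job $j\in A_i$ is designated. The credit is $p_j-\theta-2\eps$.
\item \emph{Home:} $i$ is the home of a tethered job and holds a huge job, and $B_i=\{j\in N(i):p_j>y\}$. The credit is $1-h-2\eps$.
\end{enumerate}
Call $i\in\Gamma(j)$ \emph{soft} for $j$ if $j\notin B_i$ or $B_i$ is a threshold barrier. We require that an untethered middle job that lies in some threshold barrier has at most $1/\eps$ soft machines.

The \emph{score} of $\calB$ is the sum of all credits, plus the price of the job being inserted if it has not been placed.
\end{definition}

Next we define the big jobs that are \emph{closed} on $i$; we will not try to move these to $i$. Suppose $i$ is normal, $B_i=\emptyset$, $p(S_i)<2-2h$, and $\ell_i(R_i(p(S_i)+T/2))\le D_i(S_i)$. Then the closed jobs are those of $R_i(p(S_i)+T/2)$. In all other cases they are those of $R_i(p(A_i)+p(S_i))\setminus B_i$.

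A pair $(j,i)$ is \emph{open} if $j$ is active, may move to $i$, and is neither barred nor closed on $i$.

\begin{lemma}\label{lem:count}
The sum of $z_jx_{ij}$ over the open pairs is at least the score.
\end{lemma}
\begin{proof}
For $j\in B_i$, let the \emph{paid mass} of $j$ on $i$ be $(x_{ij}-\psi)_+$ if $j$ is a middle job and $B_i$ is a threshold barrier, and $x_{ij}$ otherwise. Let $P_i$ be the total price of the paid mass on $i$, and let $Q_i$ be $\ell_i$ of the closed jobs.

An untethered middle job has unpaid barred mass at most $\psi/\eps$, by the condition on soft machines. A tethered job can lie in a threshold barrier only at its home. When it is away from home, its mass on machines to which it may not move is at most $5\eta$, by (P2). Hence a job $j\in S_i$ has total paid mass at least $(1-x_{ij}-\phi_{ij})_+$. Likewise, all the mass of an active job is paid, closed or open, except for at most $6\eta$ if it is a middle job.

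Stuck jobs are not active. So the paid mass of active jobs has price at most $\sum_i(P_i-D_i(S_i))$. The sum in the lemma is therefore at least the price of the unplaced job plus
\[
\sum_i\big(z(A_i)+D_i(S_i)-P_i-Q_i-\eps_i\big),
\]
where $\eps_i=\eps$ if $A_i$ contains a middle job and $\eps_i=0$ otherwise. We check that each term is at least the credit of $i$.

For a lock this is immediate. For an empty barrier it follows from the definition of closed jobs and (P3). For a home barrier, $z(A_i)\ge h+p(F_i)$, and we use (P2) and $h-\theta=1-h$.

For a middle barrier with $|A_i|=1$ we use (P4a). If $|A_i|\ge2$, then $z(A_i)-\ell_i-\eps\ge p_j+\omega-1-5\eps\ge p_j-\theta$.

Consider a threshold barrier, and suppose first that no job of $B'$ has paid mass on $i$. If $A_i$ is a single non-huge job, we use (P3). Otherwise $z(A_i)\ge h$ and we use (P1). Now suppose that some job of $B'$ has paid mass. Then the paid price of $B'$ is at most $\ell_i(\Lambda_i(\lambda))-\omega\psi$. If $|A_i|=1$, we use (P4b) and $\omega\psi-\psi/10\ge c$. Otherwise $z(A_i)\ge2\theta\ge\ell_i+c$.
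\end{proof}

\subsection{The Recursion}

We describe a procedure $\improve(\calB)$ for a barrier system of score $\rho\ge1/2$. It makes only moves that are legal for $\calB$. Its \emph{progress} is the total price of the jobs that were active at its start and have since moved. It returns as soon as the progress reaches $\mu\rho$, where $\mu>0$ is a sufficiently small constant. So below we always assume that the progress is less than $\mu\rho$. The notation $O(\cdot)$ and $\Omega(\cdot)$ hides factors polynomial in $1/\eps$, which do not depend on $\mu$. The words barred, active and stuck refer to $\calB$ unless we say otherwise.

A machine is \emph{damaged} if its barrier is not a lock and an active job has left it. Such a job has size more than $y$, so there are $O(\mu\rho)$ damaged machines.

The procedure calls itself on \emph{extensions} of $\calB$. To form one, we put new barriers, containing the old ones, on some \emph{task machines} that are not locked in $\calB$. We lock all other damaged machines and keep the remaining barriers. The kept barriers still satisfy Definition~\ref{def:system}: on a machine that is neither locked nor damaged, $A_i$ is unchanged and $S_i$ can only grow. A move that is legal for an extension is legal for $\calB$.

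The \emph{gain} of a task machine is its new credit minus its credit at the start of the procedure. Locking a damaged machine loses at most $1.2\le7y$, and an old lock loses the price of the jobs that left it. Hence
\begin{equation}\label{eq:score}
\text{score of the extension}\ \ge\ (1-7\mu)\rho+\text{total gain of the task machines}.
\end{equation}

For a small job $j$, let $g(j)=\min\{1-h,\theta-p_j\}$. This is $1-h$ for a light job and $\theta-p_j$ for a middle job.

\begin{lemma}\label{lem:partner}
If a small job $j\in N(i)$ is not barred on $i$ and does not fit on $i$, then locking $i$ has gain at least $g(j)+24\eps$.
\end{lemma}
\begin{proof}
If $i$ is normal and holds at most one huge job, then $z(\sigma^{-1}(i))\ge U-p_j-(1-h)$. So the new credit is at least $\theta-p_j+25\eps$. By (P1) the same bound holds for a stub. With two huge jobs, the new credit is at least $\theta-5\eps\ge2(1-h)+25\eps$. The old credit is at most $c$, unless $i$ had a home barrier. In that case the old credit is below $1-h$, and $p_j\le y=\theta-2(1-h)$.
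\end{proof}

We call a machine that is given a new barrier for the sake of a blocked small job a \emph{partner}. By Lemma~\ref{lem:count}, the open pairs of small jobs or those of big jobs have total price at least $\rho/2$.

\paragraph{The case of small jobs.} There is a set of active small jobs of total size at least $\rho/2$, each with an open pair. We plan to move each of them along such a pair, and repeat the following.
\begin{enumerate}
\item Make planned moves as long as one of them fits. A job that has moved, for any reason, leaves the plan.
\item Lock the destinations of the remaining planned moves, and call $\improve$ on this extension.
\end{enumerate}
The remaining jobs have total size at least $\rho/4$. By (P1), the small jobs permitted on one machine have total size at most $2/\beta$. So there are $\Omega(\rho)$ partners, and each gains at least $24\eps$.

The case of big jobs takes two phases, which are described next.

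\subsection{Big Jobs: Preparing the Machines}\label{sec:prepare}

The open big pairs at one job, or at one machine, have total price at most $1$. So we can greedily find $\lceil\rho/4\rceil$ of them with distinct jobs and distinct machines. Let $Z_i$ consist of $i$ and all machines that share a permitted middle job with $i$. By (P1), $|Z_i|=O(1)$, and $Z_i$ meets $O(1)$ other such sets. So we can keep $\Omega(\rho)$ of the pairs such that their sets $Z_i$ are disjoint.

We call the machines of these pairs \emph{nodes}, and denote the set of nodes by $I$. For a node $i$, let $k_i$ be its job. Let $S^0_i$ and $A^0_i$ be its initial sets of stuck and active jobs, and let $s_i=p(S^0_i)$. Since $(k_i,i)$ is open,
\[
p_{k_i}+s_i+p(A^0_i)\le W_i,
\]
and the old barrier of $i$ is empty, a threshold barrier or a middle barrier.

Node $i$ is \emph{critical} if it is normal, its old barrier is empty, $s_i<2-2h$, and $\lambda_i:=W-p_{k_i}-s_i<\theta$. In this case $(S^0_i,\lambda_i)$ is admissible. Indeed, if $\lambda_i<T/2$, then $k_i\in R_i(s_i+T/2)$, and yet $k_i$ is not closed.

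\begin{definition}
A critical node $i$ is \emph{ready} if it holds no job of size more than $\lambda_i$. Any other node is ready if the set consisting of $k_i$, $S^0_i$, $A^0_i$ and the big jobs on $i$ has total size at most $W_i$. A node is \emph{spoiled} if $k_i$ has moved, or $i$ is damaged, or $p(S_i\setminus S^0_i)>\eps/4$.
\end{definition}

A job that becomes stuck has come from a machine that bars it. So it counts towards the progress, and it never moves again. Hence only $O(\mu\rho)$ nodes are spoiled.

\begin{lemma}\label{lem:prepare}
Using $O(1/\mu)$ recursive calls, each with total gain $\Omega(\rho)$, we can obtain $\Omega(\rho)$ nodes that are ready and not spoiled.
\end{lemma}
\begin{proof}
We proceed in rounds until at least $c|I|/10$ nodes are ready or spoiled. For small $\mu$, at most half of that number are spoiled. In each round we build an extension and call $\improve$ on it. Nodes that are ready or spoiled are locked, each with gain at least $-1.1$. Every other node $i$ is treated by the first rule below that applies. Each rule uses only machines of $Z_i$ and has total gain at least $c$. So the total gain of the round is at least $c|I|/2$.

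\medskip\noindent\emph{Nodes that are not critical.}
\begin{enumerate}[label=(R\arabic*)]
\item If the old barrier is not empty, lock $i$. It holds a job of $A^0_i$ and, not being ready, another big job. The gain is at least $\omega+\theta-1-5\eps-c\ge c$.
\item Otherwise, let $\tau$ be the least size such that $k_i$, $S^0_i$ and the jobs of $\BIG_{\le\tau}$ on $i$ have total size more than $W_i$. Use the threshold barrier with this $\tau$ and $B'=\emptyset$. The gain is $c$.
\end{enumerate}

\noindent\emph{Critical nodes.} Let $B'_i$ consist of the jobs of $\Lambda_i(\lambda_i)$ that are tethered, or that have at most $1/\eps$ soft machines in $\calB$. Rules (R3) and (R5) designate a job on $i$, together with one or more destinations for it. We keep this choice until the job leaves $i$. Whenever the job fits on one of its destinations, we move it there and reconsider the node.
\begin{enumerate}[label=(R\arabic*),start=3]
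\item Suppose $i$ holds a job $j\in B'_i$. All barriers that we put on $i$ contain $B'_i$, so $j$ has been on $i$ from the start. It is not stuck, because $p_j>s_i$. Designate $j$ and one destination that does not bar it. Put the middle barrier $B'_i$ on $i$ and lock the destination. By Lemma~\ref{lem:partner}, the gain is at least $22\eps$.

\item Suppose $i$ holds a big job. Let $\tau$ be the least size of such a job, and use the threshold barrier with this $\tau$ and $B'=B'_i$. Since $\tau>\lambda_i$, we have $k_i\in R_i(\tau+s_i)$. The gain is $c$. The condition on soft machines is preserved, because a machine that is soft for a job in the extension is also soft for it in $\calB$.

\item Otherwise $i$ holds a middle job $j\notin B'_i$ of size more than $\lambda_i$. Designate $j$ and lock $i$. The load of $i$ exceeds $s_i+\lambda_i\ge h+29\eps$, so $i$ gains at least $-(1-h)+24\eps$.

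If $j$ is not tethered, it has more than $1/\eps$ soft machines. So it lies in no threshold barrier of $\calB$, and none of these machines bars it. Take $1/\eps$ of them, other than $i$, as destinations and lock them. By Lemma~\ref{lem:partner} they gain at least $24$ in total.

If $j$ is tethered, its home is not $i$, because $j\notin B'_i$. The home does not bar $j$, since otherwise $j$ would be stuck and $i$ spoiled. Take the home as the destination. If it holds a huge job, give it the home barrier, with gain at least $1-h-2\eps-c$. Otherwise lock it, with gain at least $U-\theta-1-5\eps-c\ge1-h$.
\end{enumerate}

It remains to count the rounds. The barrier on a node only grows from round to round. In particular, $\tau$ never decreases in (R2) and (R4), because no job of $\BIG_{\le\tau}$ can enter. A machine holds at most four middle jobs, and a designated job cannot return, so each node designates at most eight jobs. The home in (R5) may pass from a home barrier to a lock, but not back while the same job is designated. So only $O(\rho)$ machines are ever task machines or damaged, and each changes its barrier $O(1)$ times.

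Between two changes, a machine loses jobs barred by the extension of total price at most $2$, plus what we move onto it between calls. We move a total size of $O(\rho)$. So the progress of all the calls adds up to $O(\rho)$, while each call makes progress at least $\mu\rho$.
\end{proof}

\subsection{Big Jobs: Evicting the Small Jobs}\label{sec:evict}

We continue with the nodes given by Lemma~\ref{lem:prepare}. For each small job on such a node that is neither active nor stuck, we plan a move to a machine that does not bar it. Let $v_{ia}$ be the total size planned from node $i$ to machine $a$. Define the \emph{conflict} between nodes $i$ and $i'$ as
\[
v_{ii'}+v_{i'i}+\sum_av_{ia}v_{i'a}.
\]
Since $\sum_av_{ia}\le2$ and $\sum_iv_{ia}\le2/\beta$, each node has total conflict $O(1)$.

Scan the nodes, and accept a node if its total conflict with those accepted earlier is at most $\zeta=\eps^3/100$. The set $I'$ of accepted nodes has size $\Omega(\rho)$, and the conflicts inside it add up to at most $\zeta|I'|$. We abandon the other nodes and their plans. We also abandon the nodes that plan more than $\eps/4$ into $I'$; there are at most $4\zeta|I'|/\eps$ of them. For the rest, we cancel the planned moves into $I'$.

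A remaining node is \emph{live} until $k_i$ moves or $i$ is damaged. Only $O(\mu\rho)$ nodes cease to be live, so the set $L$ of live nodes always has $|L|\ge|I'|/2$. We repeat the following.
\begin{enumerate}
\item As long as possible, make a planned move from a live node that fits, or move $k_i$ to a live node $i$ on which it fits. A job that has moved leaves the plan.
\item Let $P$ be the set of destinations of the remaining planned moves of live nodes. Lock $L\cup P$ and call $\improve$ on this extension.
\end{enumerate}

\begin{lemma}\label{lem:evict}
In every such extension, $|P|\ge|L|/2$ and the total gain is at least $\eps|P|$.
\end{lemma}
\begin{proof}
Let $i$ be live. It was ready, nothing has entered it since, and $k_i$ does not fit. So $i$ is normal, and $z(\sigma^{-1}(i))\ge h$. Its jobs are $S^0_i$, $A^0_i$, big jobs, planned jobs, and other jobs of total size at most $\eps/2$. The last are the newly stuck jobs and those whose moves were cancelled. As $U=W+\eps$, the planned jobs on $i$ have total size more than $\eps/2$.

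We choose a set $Y_i$ of planned jobs on $i$, with $p(Y_i)\ge\eps/4$ and a common value $g_i$ of $g(\cdot)$, such that
\begin{equation}\label{eq:node}
z(\sigma^{-1}(i))\ge1-g_i .
\end{equation}
If the light planned jobs have total size at least $\eps/4$, they form $Y_i$, and \eqref{eq:node} holds with $g_i=1-h$. Otherwise let $Y_i=\{j\}$ for a planned middle job $j$. Then \eqref{eq:node} says that the other jobs on $i$ have total price at least $2-2h$. Suppose they do not. Then $j$ is the only non-light job on $i$, the old barrier is empty, and $s_i<2-2h$. Since $k_i$ does not fit, $p_{k_i}+s_i+p_j>U-3\eps/4>W$. So $i$ is critical and $p_j>\lambda_i$, which contradicts readiness.

By \eqref{eq:node}, node $i$ gains at least $-g_i-6\eps$. For $a\in P$, let $\bar g_a$ be the largest $g(j)$ of a remaining job planned from a live node to $a$. By Lemma~\ref{lem:partner}, $a$ gains at least $\bar g_a+24\eps$.

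Let $u_{ia}\le4v_{ia}/\eps$ be the fraction of $p(Y_i)$ that is planned to $a$, and let $u_a=\sum_{i\in L}u_{ia}$. As all $u_{ia}$ lie in $[0,1]$, we have $(u_a-1)_+\le\sum_{i<i'}u_{ia}u_{i'a}$. Therefore
\[
\sum_a(u_a-1)_+\le16\zeta|I'|/\eps^2\le\eps|L|/3 .
\]
Since $\sum_au_a=|L|$, this gives $|P|\ge(1-\eps/3)|L|$. Moreover,
\[
\sum_{i\in L}(g_i+6\eps)\le\sum_{a\in P}u_a(\bar g_a+6\eps)\le\sum_{a\in P}(\bar g_a+6\eps)+\eps|L|/3 .
\]
So the total gain is at least $18\eps|P|-\eps|L|/3\ge\eps|P|$.
\end{proof}

\subsection{Running Time and Proof of Theorem~\ref{thm:main}}

For a recursive call made in the case of small jobs or in Section~\ref{sec:evict}, let $\pi$ be the number of partners. For a call made in Section~\ref{sec:prepare}, let $\pi=0$. In every case the total gain is $\Omega(\rho+\pi)$. We fix $\mu=\eps^{O(1)}$ small enough for all the estimates above. By \eqref{eq:score}, there is a constant $\gamma=\eps^{O(1)}$ such that the call has score at least $\rho+\gamma(\rho+\pi)$.

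Say that a call has \emph{scale} $r$ if $2^r\rho\le\rho+\pi<2^{r+1}\rho$. We claim that one execution of $\improve$ makes $O(1/\mu)$ calls of each scale. For Section~\ref{sec:prepare} this is Lemma~\ref{lem:prepare}. In the other two loops the set of task machines only shrinks, and each task machine is locked until it is dropped. During the calls of scale $r$ there are thus $O(2^r\rho)$ task or damaged machines. They hold jobs of total price $O(2^r\rho)$, and between calls we move a total size of $O(\rho)$ onto them. Any other progress of a call is also progress of the caller. Each call makes progress at least $\mu\gamma2^r\rho$, which proves the claim.

Every credit is at most $2$ and there are at most $2m$ machines, so no score exceeds $\rho_{\max}=4m+1$. Hence the recursion has depth $O(\log m)$. Since every loop makes a bounded number of calls, the procedure terminates, and it can do so only by reaching progress $\mu\rho$.

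Let $t(\rho)$ be the largest number of executions in the recursion tree of a call of score at least $\rho$. Then $t(\rho)=0$ for $\rho>\rho_{\max}$, and for a constant $\kappa=\mathrm{poly}(1/\eps)$,
\[
t(\rho)\le1+\kappa\sum_{r\ge0}t\big((1+\gamma2^r)\rho\big).
\]
Choose $b=\mathrm{poly}(1/\eps)$ with $\kappa\sum_{r\ge0}(1+\gamma2^r)^{-b}\le1/2$. By induction, $t(\rho)\le2(\rho_{\max}/\rho)^b$. Apart from its recursive calls, each execution takes polynomial time. So $\improve$ runs in polynomial time.

To insert a big job $k$, we call $\improve$ with all barriers empty. The score is $z_k>1/2$, and $k$ is the only active job. So the call returns with $k$ placed and all earlier jobs still assigned. After at most $n$ insertions, all jobs are assigned within the capacities. By Theorem~\ref{thm:sparse} we obtain a schedule of the original instance with makespan at most $U\le\frac{5+\sqrt5}{4}+31\eps$. This proves Theorem~\ref{thm:main}. \qed

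\end{document}
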